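# Flat moduli descriptions of local models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be any prime and let $G$ be a reductive group over the completed maximal unramified extension of a $p$-adic field. For every parahoric level and every minuscule cocharacter, we define a moduli functor by linear algebra. We prove that it is flat and is represented by the Scholze–Weinstein local model. The functor classifies one line in an explicit lattice for each vertex of the facet, subject to one condition for each pair of vertices. There is no restriction on the type or the ramification of $G$.

## 1. Introduction

### 1.1.

The singularities of Shimura varieties with parahoric level are described by local models. In the PEL case, Rapoport and Zink [RZ] defined these by a moduli problem. It is flat for unramified linear and symplectic groups [Gö1, Gö2], but not in general, and corrections have been sought one family of groups at a time; see [PRS].

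For even orthogonal groups and $p>2$, Pappas and Rapoport [PR2] proposed the spin condition. Topological flatness of the resulting scheme is due to Smithling [Sm] at Iwahori level and to Yang [Ya] at all parahoric levels. Flatness was then proved by Yang–Zachos–Zhao [YZZ]. For recent work on ramified unitary groups, see [Luo].

There is also a canonical local model for every group. It was characterized by Scholze–Weinstein [SW] and constructed in [AGLR, GL], following [PZ]. It is obtained as a closure, so its definition does not describe its functor of points.

**Problem 1.1.** Find a flat moduli description of the local model for every reductive group, parahoric subgroup and minuscule cocharacter.

The closest earlier result is due to Lourenço–Richarz–Viehmann–Wedhorn [LRVW]. For essentially tamely ramified groups and arbitrary cocharacters, they describe the v-sheaf local model by lattice inclusions. This gives topological flatness of their moduli problems and leaves the scheme structure open. In this paper we give a scheme-theoretic solution of Problem 1.1, using a different functor.

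### 1.2. Main results

Let $F$ be the completed maximal unramified extension of a finite extension of $\mathbb Q_p$. Local models are compatible with unramified base change and with products. Up to extension of the reflex field, they depend only on the adjoint data [AGLR]. We may therefore assume that $G$ is simply connected and $F$-simple, and that $\mu$ is a non-trivial minuscule cocharacter of $G_{\rm ad}$, with reflex field $E$.

Let $X$ be the flag variety of $\mu$ and $X\subset\mathbb P(V_1)$ its minimal equivariant embedding. Set $V_c=H^0(X,\mathcal O(c))^*$. Then $V_{c+c'}$ is the Cartan component of $V_c\otimes V_{c'}$.

Let $y_i$ ($i\in\mathbb I$) be the vertices of an alcove in the building of $G$, and let $a_i$ be the dual Kac labels. In §2 we attach to $y_i$ an $\mathcal O_E$-lattice
$$\mathcal V_i\subset V_{a_i}.$$
It is generated, under the stabilizer of $y_i$, by finitely many extremal weight vectors, scaled to have the same norm at $y_i$. Put
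$$(\mathcal V_i\otimes\mathcal V_j)_+=(\mathcal V_i\otimes\mathcal V_j)\cap V_{a_i+a_j}.$$

**Definition 1.2.** Let $\emptyset\ne J\subset\mathbb I$. The *Plücker local model* $\mathrm M_J^{\rm Pl}$ sends an $\mathcal O_E$-algebra $R$ to the set of families $(\ell_j)_{j\in J}$ such that:

- **PL1.** $\ell_j$ is a locally direct summand of rank one of $\mathcal V_j\otimes R$;
- **PL2.** $\ell_i\otimes\ell_j\subset(\mathcal V_i\otimes\mathcal V_j)_+\otimes R$ for all $i,j\in J$, including $i=j$.

Let $\mathrm M_J$ be the canonical local model for the facet with vertices $y_j$, $j\in J$. Every parahoric subgroup is conjugate to that of such a facet.

**Theorem 1.3.** *The scheme $\mathrm M_J^{\rm Pl}$ is flat over $\mathcal O_E$ and equivariantly isomorphic to $\mathrm M_J$. In particular, it is normal with reduced special fiber.*

The strata of the special fiber also have a moduli description. For $w$ in the admissible set, let $\mathcal V_{j,w}\subset\mathcal V_j\otimes k$ be the span of the lines $\ell_j$ at the $k$-points of the Schubert cell of $w$.

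**Theorem 1.4.** *The reduced closure of this cell in $\mathrm M_J\otimes k$ represents the subfunctor given by $\ell_j\subset\mathcal V_{j,w}\otimes R$ for all $j\in J$. Scheme-theoretic intersections of reduced unions of such closures are reduced.*

For the groups of [Ya], Theorem 1.3 takes the following form, valid also for $p=2$ (see Example 2.3).

**Corollary 1.5.** *Let $X$ be one family of maximal isotropic subspaces in a split quadratic space of dimension $2n\ge8$. Here $\mathbb I=\{0,0',2,\dots,n-2,n,n'\}$, with vertex lattices $\Lambda_i$. The local model represents the functor of Definition 1.2, where $\mathcal V_i$ is the half-spin lattice for $i=0,0',n,n'$, and*
$$\mathcal V_i=\sum_{U\in X(F)}\textstyle\bigwedge^n(U\cap\Lambda_i)\qquad(2\le i\le n-2).$$

**Remark 1.6.**

1. Theorem 1.3 includes GSpin groups, the types $E_6$ and $E_7$, all Weil restrictions, and the wildly ramified groups at $p=2,3$.
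2. The Cartan component is an eigenspace of the Casimir operator. Thus PL2, like the spin condition, is defined by intersecting a lattice with an eigenspace.
3. At hyperspecial level, the two theorems are the classical results on equations of flag and Schubert varieties [Ra, KR].
4. We use the existence and normality of $\mathrm M_J$ as an input. We do not assert that $\mathrm M_J^{\rm Pl}$ is a subfunctor of the Rapoport–Zink functor, nor that the functors of [LRVW] are flat.

### 1.3.

We study the multigraded ring $\mathsf R$ of functions on the cone over $X$ that are integral on the Iwahori orbits of the scaled extremal vectors. We first embed $\mathsf R\otimes k$ in the ring of sections on the admissible locus in the Witt vector affine flag variety.

Successive orders of vanishing then attach a Lakshmibai–Seshadri path to every section. This idea comes from Chirivì–Fang–Littelmann [CFL]; see also Knutson [Kn]. Every admissible path occurs, by a dimension count using Zhu's coherence theorem [Zhu]. The use of such a count goes back to [PR1]. We need only the numerical statement, over $\mathbb C$, which is why wild ramification causes no difficulty.

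Finally, we filter the relations of $\mathsf R\otimes k$ by paths, adapting an argument from standard monomial theory [LLM]. By a theorem of He–Yu [HY], which rests on [HH], each graded piece is the ideal of a single Schubert variety. This reduces all relations to relations between two vertices.

### 1.4. Organization

In §2 we construct the lattices. In §3 we recall the results we use and construct smooth models of the Schubert cells. In §4 we determine $\mathsf R\otimes k$. Theorems 1.3 and 1.4 are proved in §5.

### 1.5. Notation

We write $\mathcal O,\pi,k$ for the ring of integers, a uniformizer and the residue field of $F$, and $\varpi$ for a uniformizer of $E$. The valuation $\omega$ satisfies $\omega(\pi)=1$. Projective spaces parametrize lines. In a poset, $v\lessdot w$ means that $w$ covers $v$.

For $\eta=(n_i)\in\mathbb N^{\mathbb I}$, put $c(\eta)=\sum n_ia_i$. The standard basis of $\mathbb N^{\mathbb I}$ is $(\mathbf e_i)$.

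## 2. Parahoric lattices

In this section we define the lattices $\mathcal V_i$ and the ring $\mathsf R$.

### 2.1. Affine roots

Write $G=\operatorname{Res}_{K/F}H$ with $H$ absolutely simple, and let $e=[K:F]$. The group $G$ is quasi-split. Fix a maximal split torus $S$, with centralizer $T$, normalizer $N_G$ and relative Weyl group $W_0$. Choose $\mu$ dominant for an $F$-rational Borel subgroup containing $T$.

Equip $X_*(T)_{\mathbb R}$ with the Weyl-invariant inner product for which short coroots have square length $2$. We use it to identify $X_*(S)_{\mathbb R}$ with its dual. The highest weight of $V_1$ is $(\mu,\cdot)$, which is a fundamental weight on each geometric factor where $\mu$ is non-trivial.

Let $\mathcal A$ be the apartment of $S$. An element $t\in T(F)$ acts on it by the translation whose pairing with a character $\chi$ is $-\omega(\chi(t))$. For an affine root $\alpha$ in the sense of [Ti, §1.6], let $\dot\alpha$ be its gradient, and define the affine function $\alpha^\vee=2\alpha/(\dot\alpha,\dot\alpha)$.

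Fix an alcove $\mathfrak a\subset\mathcal A$ with vertices $y_i$ and simple affine roots $\alpha_i$, so that $\alpha_i(y_j)=0$ for $i\neq j$. The dual Kac labels satisfy
$$\sum_i a_i\alpha_i^\vee=1.\tag{2.1}$$

To check the constant, take a suitable special vertex as origin. If the relative root system is reduced, let $\delta\le3$ be the largest size of a Galois orbit on the Dynkin diagram of $H$. Then $\alpha_0=\frac1{\delta e}-\theta$ with $(\theta,\theta)=\frac2{\delta e}$, so $\alpha_0^\vee+\theta^\vee=1$. Otherwise $\alpha_0=\frac1{2e}-2\theta$ with $(\theta,\theta)=\frac1{2e}$, so $2\alpha_0^\vee+\theta^\vee=1$. These descriptions hold for all $p$ [BT, §4.2].

It follows that $a_i\alpha_j^\vee(y_i)=\delta_{ij}$, and that $a_i\alpha^\vee(y_i)\in\mathbb Z$ for every affine root $\alpha$.

Let $\mathcal G_J$ be the parahoric group scheme of the facet with vertices $y_j$, $j\in J$. Put $P_i=\mathcal G_{\{i\}}(\mathcal O)$, $\mathcal I=\mathcal G_{\mathbb I}$ and $I=\mathcal I(\mathcal O)$.

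### 2.2. The lattices

Fix a special vertex $o$ and a highest weight vector $\xi_\mu\in V_1$. For $\lambda\in W_0\mu$, put $\xi_\lambda=n\xi_\mu$, where $n\in N_G(F)$ fixes $o$ and sends $\mu$ to $\lambda$. This is well defined up to $\mathcal O_E^\times$. Let $x_\lambda\in X(E)$ be the line it spans.

We regard $V_c$ as a subspace of $V_1^{\otimes c}$. For $y\in\mathcal A$ and $b\in E^\times$, set
$$\omega_y(b\,\xi_\lambda^{\otimes c})=\omega(b)+c\,(\lambda,y-o).$$
For such vectors $\xi$ we have
$$\omega_{ny}(n\xi)=\omega_y(\xi)\qquad(n\in N_G(F)),\tag{2.2}$$
as one checks separately for $n\in T(F)$ and for $n$ fixing $o$.

**Lemma 2.1.** *For each $i$ there are vectors $\xi_{i,\lambda}\in E^\times\xi_\lambda^{\otimes a_i}$ such that $\omega_{y_i}(\xi_{i,\lambda})$ is independent of $\lambda\in W_0\mu$.*

*Proof.* We need $a_i(\lambda-\lambda',y_i-o)\in\omega(E^\times)$ for $\lambda,\lambda'\in W_0\mu$. It suffices to take $\lambda'=s_\alpha\lambda$ with $\alpha(o)=0$. The number is then $a_i\alpha^\vee(y_i)\,\dot\alpha(\lambda^\natural)$, where $\lambda^\natural$ is the Galois average of $\lambda$. The Galois orbit of $\lambda$ has $[E:F]$ elements, so $\dot\alpha(\lambda^\natural)\in[E:F]^{-1}\mathbb Z=\omega(E^\times)$. ∎

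**Definition 2.2.** Let $\mathcal V_i$ be the $\mathcal O_E$-span of the vectors $g\xi_{i,\lambda}$, for $g\in P_i$ and $\lambda\in W_0\mu$.

This is a lattice, since $P_i$ is bounded and Zariski dense. It is well defined up to homothety. The dual of the span of a single orbit is essentially a parahoric induced module of [LRVW]. Here we add these spans, and their relative scaling matters.

The vectors $g\xi_{i,\lambda}$ with $g\in I$ already span $\mathcal V_i$. Indeed, let $B_\lambda\supset T$ be a rational Borel subgroup fixing $x_\lambda$. The Bruhat decomposition of the reductive quotient gives
$$P_i=I\cdot(P_i\cap N_G(F))\cdot(P_i\cap B_\lambda(F)).$$
The last factor multiplies $\xi_{i,\lambda}$ by units. By (2.2), the middle factor permutes the $\xi_{i,\lambda}$ up to units.

For $\eta=(n_i)$, put $\xi_{\eta,\lambda}=\bigotimes_i\xi_{i,\lambda}^{\otimes n_i}\in V_{c(\eta)}$, and define
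$$\mathsf R_\eta=\{f\in V_{c(\eta)}^*\mid f(g\xi_{\eta,\lambda})\in\mathcal O_E\text{ for all }g\in I,\ \lambda\in W_0\mu\}.$$
Each $\mathsf R_\eta$ is a lattice in $H^0(X,\mathcal O(c(\eta)))$. The sum $\mathsf R=\bigoplus_\eta\mathsf R_\eta$ is a ring, and $\mathsf R_{\mathbf e_i}=\mathcal V_i^*$. Put $\bar{\mathsf R}=\mathsf R\otimes k$.

**Example 2.3.** For $G=\mathrm{SL}_n$ and $X=\mathrm{Gr}(d,n)$, the $\mathcal V_i$ are the $d$-th exterior powers of the standard lattices.

For $G=\mathrm{Spin}_{2n}$, we have $a_i=1$ at the four hyperspecial vertices and $a_i=2$ elsewhere. The representation $V_1$ is half-spin, and $V_2\subset\bigwedge^nF^{2n}$. Use a split basis as in [Ya], with
$$\Lambda_i=\mathcal O\langle\pi^{-1}e_1,\dots,\pi^{-1}e_i,e_{i+1},\dots,e_{2n}\rangle,$$
and take $o=y_0$. Then $\xi_\lambda^{\otimes2}=\bigwedge_{m\in Q}e_m$ for a subset $Q$, and
$$2(\lambda,y_i-o)=\#(Q\cap[1,i])-i/2.$$
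So for $2\le i\le n-2$ we may take $\xi_{i,\lambda}$ to generate $\bigwedge^n(U\cap\Lambda_i)$, where $U$ is the subspace $x_\lambda$. Since $X(F)=\bigcup_\lambda P_ix_\lambda$, we obtain the lattices of Corollary 1.5.

## 3. Local models and their Schubert cells

We recall the geometric and combinatorial results that we need. We then describe the Schubert varieties in codimension one.

### 3.1. Local models

Let $\widetilde W$ be the Iwahori–Weyl group of $G_{\rm ad}$. Let $W_J$ be the subgroup of the affine Weyl group fixing all $y_j$, $j\in J$. We write $\rho_J$ for the projection $\widetilde W\to\widetilde W/W_J$, and also for the corresponding projection of Witt vector affine flag varieties.

Let $C_w\subset Y_w$ be the Schubert cell and Schubert variety of $w\in\widetilde W$. We use the following facts.

**(A)** [AGLR, GL] The scheme $\mathrm M_J$ is normal, flat and projective over $\mathcal O_E$, with generic fiber $X$ and reduced special fiber. It carries an action of $\mathcal G_J$. For $J'\subset J$ there is an equivariant map $\mathrm M_J\to\mathrm M_{J'}$ extending the identity of $X$.

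Put $\mathrm M=\mathrm M_{\mathbb I}$. The perfections of the special fibers of $\mathrm M$ and $\mathrm M_J$ are
$$A=\bigcup_{w\in\mathrm{Adm}}C_w\qquad\text{and}\qquad A_J=\rho_J(A),$$
compatibly with the transition maps and the actions. In particular, $I$ acts on $A$ through $\mathcal I(k)$.

The admissible set $\mathrm{Adm}$ is a lower set for the Bruhat order. Its maximal elements are the translations $t_\lambda$, $\lambda\in W_0\mu$, which have length $\dim X$. The section $x_\lambda$ of $\mathrm M$ specializes to $t_\lambda$. (The opposite sign convention replaces $\mu$ by $\mu^{-1}$ and affects nothing below.)

**(B)** [HZ], [AGLR, §3] At every parahoric level, Schubert varieties are perfections of normal projective varieties. The $S_k$-fixed points of $A$ are the points $w\in\mathrm{Adm}$. There are ample line bundles $L_i$ on $A_{\{i\}}$ whose pullbacks to $A$ have degree $\delta_{ij}$ on the standard curves joining $w$ and $ws_j$. Degrees are measured on the flag variety $\mathbb P^1$ of the parahoric group scheme of the wall $\alpha_j=0$.

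Put $L_\eta=\bigotimes L_i^{n_i}$. If $\eta$ has support $J$, this is an ample line bundle on $A_J$.

### 3.2. Lakshmibai–Seshadri paths

For $v\lessdot w$, write $w=s_\beta v$ with $\beta$ positive on $\mathfrak a$, and put
$$b_\eta(w,v)=\sum_in_ia_i\,\beta^\vee(vy_i)\in\mathbb N.$$

Let $\eta\neq0$ have support $J$. We identify $\widetilde W/W_J$ with the set of minimal coset representatives. Its covers are covers in $\widetilde W$, and $b_\eta$ is positive on them.

An *LS path of shape $\eta$* is a formal sum
$$\gamma=\sum_{j=1}^rm_j[v_j],\qquad v_1>\dots>v_r\text{ in }\widetilde W/W_J,\qquad m_j\in\mathbb Q_{>0},\qquad\sum m_j=1,$$
with the following property. For each $j<r$, there is a saturated chain from $v_j$ to $v_{j+1}$ in $\widetilde W/W_J$ on each cover of which $(m_1+\dots+m_j)b_\eta$ is an integer. The $v_j$ are the *directions* of $\gamma$.

For a non-empty lower set $\Theta\subset\mathrm{Adm}$, let $\mathrm{LS}_\eta(\Theta)$ be the set of paths with $v_1\in\rho_J(\Theta)$. Write $\mathrm{LS}_\eta(w)$ if $\Theta=\{x\mid x\le w\}$, and $\mathrm{LS}_\eta$ if $\Theta=\mathrm{Adm}$. By convention $\mathrm{LS}_0(\Theta)$ has one element.

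We recall Deodhar's lemma (see [LS, §3]). Let $v$ be a coset and $w\in\widetilde W$. The elements of $v$ below $w$, if there are any, have a maximum. The elements of $v$ above $w$, if there are any, have a minimum. In addition, a non-empty intersection $v\cap\mathrm{Adm}$ has a maximum [HY].

For $\gamma\in\mathrm{LS}_\eta$ we may therefore define
$$w_1=\max(v_1\cap\mathrm{Adm}),\qquad w_{j+1}=\max\{x\in v_{j+1}\mid x\le w_j\},\qquad w(\gamma)=w_r.\tag{3.1}$$

**Proposition 3.1.** *For $\eta\ne0$ and any $\eta'$:*

1. $\#\mathrm{LS}_\eta=\dim V_{c(\eta)}$.
2. $\#\mathrm{LS}_{\eta+\eta'}=\sum_{\gamma\in\mathrm{LS}_\eta}\#\mathrm{LS}_{\eta'}(w(\gamma))$.

*Proof.* (1) Let $H'$ be the simply connected quasi-split group over $\mathbb C((t))$ with the same Dynkin diagram and the same Galois orbits on it as $H$. Its affine root system is that of $G$, up to scaling. The set $\mathrm{Adm}$ becomes the admissible set of the sum of the dominant geometric components $\mu_\varphi$ of $\mu$.

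The affine flag varieties of $H'$ are Kac–Moody flag varieties [PR1]. By [Li], $\#\mathrm{LS}_\eta(\Theta)$ is the dimension of the space of sections of the line bundle of weight $\eta$ on the union of complex Schubert varieties indexed by $\rho_J(\Theta)$.

By [HH, Proposition 5.1], $\rho_J(\mathrm{Adm})=\rho_J(W_J\mathrm{Adm}\,W_J)$. The coherence theorem [Zhu] says that the dimension for this union is $\prod_\varphi h^0(X_\varphi,\mathcal O(c(\eta)))$, where $X_\varphi$ is the flag variety of $\mu_\varphi$. This product is $\dim V_{c(\eta)}$.

(2) We may assume $\eta'\ne0$. Call a pair $(\gamma,\gamma')$ of paths of shapes $\eta,\eta'$ *standard on $w$* if the directions of $\gamma$, followed by those of $\gamma'$, lift to a weakly decreasing sequence of elements $\le w$. The number of such pairs is $\#\mathrm{LS}_{\eta+\eta'}(w)$, by [Li]; see also [LLM, LS].

By Deodhar's lemma, if a pair is standard on some element, then it is standard on a smallest one. Möbius inversion therefore shows that $\#\mathrm{LS}_{\eta+\eta'}$ counts the pairs that are standard on some element of $\mathrm{Adm}$. By the maximality in (3.1), these are the pairs with $\gamma\in\mathrm{LS}_\eta$ and $\gamma'\in\mathrm{LS}_{\eta'}(w(\gamma))$. ∎

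### 3.3. Smooth models of the cells

For $w\in\mathrm{Adm}$, let $D_w$ be the quotient of $\mathcal I_k$ by the reduced stabilizer of $w$. Its perfection is $C_w$. The next two lemmas are variants of constructions in [AGLR]. We prove them in the form we need, for all groups.

**Lemma 3.2.** *Each $D_w$ is an affine space. Let $v\lessdot w=s_\beta v$ in $\mathrm{Adm}$, with $\beta$ positive. Then the open subset $C_w\cup C_v$ of $Y_w$ is the perfection of a smooth $\mathcal I_k$-variety $U_{w,v}$ whose orbits are $D_w$ and $D_v$. The torus $S_k$ acts on the normal line to $D_v$ at $v$ with weight $-\dot\beta$.*

*Proof.* We use induction on the length of $w$. Choose $s=s_i$ with $sw<w$. Let $\mathcal P$ be the parahoric group scheme of the corresponding wall, and let $n\in\mathcal P(\mathcal O)$ represent $s$.

The group $\mathcal P(\mathcal O)$ acts on $Y_w$ through $\mathcal P(k)$. Indeed, by the big cell [BT, §4.6], its congruence kernel is the product of those of the torus and the root group schemes. Each of these schemes is shared with $\mathcal I$ or with $n\mathcal In^{-1}$. The congruence kernels of the latter two groups act trivially on $Y_w$, by (A).

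Let $\bar B\subset\mathcal P_k$ be the image of $\mathcal I_k$, so that $\mathcal P_k/\bar B=\mathbb P^1$. Since $\mathcal I$ is the dilatation of $\mathcal P$ along $\bar B$, the map $\mathcal I_k\to\bar B$ is smooth. Hence $\mathcal I_k$ acts through $\bar B$ on every reduced equivariant model of a subset of $Y_w$.

Suppose $x<sx\le w$. We claim that
$$\bar Bn\bar B\times^{\bar B}D_x=D_{sx}.\tag{3.2}$$
Put $\bar B_0=\bar B\cap n\bar Bn^{-1}$. Let $\bar U\subset\bar B$ be the special fiber of the root group scheme of $\mathcal P$ in the direction of $\dot\alpha_i$. Both groups are smooth, and the product map $\bar B_0\times\bar U\to\bar B$ is smooth and surjective. The group $\bar U$ fixes $x$, because $\alpha_i>0$ on $x\mathfrak a$. So the orbit map $\bar B_0\to D_x$ is smooth and surjective.

The left side of (3.2) is fibered over $\bar B/\bar B_0=\mathbb A^1$ with fiber $D_x$, and $n$ normalizes $\bar B_0$. It is therefore a single $\bar B$-orbit with smooth orbit map. This proves (3.2). It also shows that $D_{sx}\simeq\mathbb A^1\times D_x$, which gives the first assertion.

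If $v=sw$, put $U_{w,v}=\mathcal P_k\times^{\bar B}D_v$. The normal weight is then $-\dot\alpha_i$. Otherwise $sv<v$ and $sv\lessdot sw$, and we put $U_{w,v}=\bar Bn\bar B\times^{\bar B}U_{sw,sv}$. The normal weight is the image under $s$ of that for $(sw,sv)$.

In both cases (3.2) identifies the orbits. The perfection of $U_{w,v}$ is the preimage of $C_w\cup C_v$ under the proper map $\mathcal P_k^{\rm perf}\times^{\bar B^{\rm perf}}Y_{sw}\to Y_w$. It maps bijectively onto $C_w\cup C_v$, hence isomorphically. ∎

**Lemma 3.3.** *The orbit of $t_\lambda$, as an open subscheme of $\mathrm M_k$, is $D_{t_\lambda}$.*

*Proof.* Let $Q\subset G_E$ be the stabilizer of $x_\lambda$, and let $\mathcal Q$ be its closure in $\mathcal I_{\mathcal O_E}$. We show that $\mathcal Q$ is smooth. By the big cell, it suffices to treat the closure of $Q\cap U_\theta$ in each relative root group scheme.

By [BT, §4.3], this root group scheme is the affine space of a lattice. For non-multipliable $\theta$, the subgroup $Q\cap U_\theta$ is a linear subspace.

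For multipliable $\theta$, the group $U_\theta$ consists of pairs $(u,v)$ with $v+\bar v=u\bar u$. The linear coordinates are $(u,v-\tau u\bar u)$, for an element $\tau$ of trace one. Over $\bar F$, the group is a product of Heisenberg groups. Since $\lambda$ is minuscule, $Q$ meets each factor either in the whole factor, or in $\{u=v=0\}$, or in $\{\bar u=v=0\}$. All three are linear in these coordinates. The closure of a linear subspace is smooth, so $\mathcal Q$ is smooth.

The quotient $\mathcal I_{\mathcal O_E}/\mathcal Q$ is a smooth separated scheme [An]. Its map to $\mathrm M$ is birational, and it is quasi-finite because $\dim C_{t_\lambda}=\dim X$. As $\mathrm M$ is normal, the map is an open immersion. The stabilizer of $t_\lambda$ is thus the smooth group $\mathcal Q_k$. ∎

## 4. Sections of line bundles

In this section we realize $\bar{\mathsf R}$ as a ring of sections on $A$ and construct bases indexed by paths.

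### 4.1. Lifting line bundles

**Lemma 4.1.** *There is a power $q$ of $p$ such that each $L_i^q$ lifts to a $\mathcal G_{\{i\}}$-linearized line bundle $\mathcal L_i$ on $\mathrm M_{\{i\}}$.*

*Proof.* A $p$-power of $L_i$ descends to the special fiber. For any fixed $m$, a further $p$-power lifts modulo $\varpi^m$.

For large $m$, the logarithm identifies the sheaf $1+\varpi^m\mathcal O$ on the formal completion with $\varpi^m\mathcal O$. The obstruction to lifting to the formal completion therefore lies in $H^2(\mathrm M_{\{i\}},\mathcal O)$. This module has finite length, since $H^2(X,\mathcal O)=0$. So another $p$-power lifts, and the lift is algebraic by Grothendieck's existence theorem.

The generic fiber of the lift is linearized because $G$ is simply connected. View the linearization as a rational isomorphism of line bundles on the normal scheme $\mathcal G_{\{i\}}\times\mathrm M_{\{i\}}$. Its divisor is a combination of the products of $\mathcal G_{\{i\},k}$ with the components of the special fiber. It is trivial along the identity section, so it is zero. ∎

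Put $\mathcal L_\eta=\bigotimes\mathcal L_i^{n_i}$. It lifts $L_\eta^q$, and it is ample on $\mathrm M_J$ when $\eta$ has support $J$.

The linearizations assign to the fiber of $L_\eta$ at $w$ a rational $S_k$-weight $\mathrm{wt}_\eta(w)$. The curve joining $w$ and $ws_i$ has tangent weight $-w\dot\alpha_i$ at $w$. Hence $\mathrm{wt}_\eta(w)-\mathrm{wt}_\eta(ws_i)=-n_iw\dot\alpha_i$. By (2.1), this gives
$$\mathrm{wt}_\eta(w)=-\sum_in_ia_i\,(wy_i-o)+\text{constant}.\tag{4.1}$$

Let $\psi_w$ be a trivialization of $L_\eta$ on $C_w$. It exists, and is unique up to $k^\times$, because $D_w$ is an affine space. For $v\lessdot w$, let $\operatorname{ord}_v$ denote the order of vanishing along $C_v$, normalized by the model $U_{w,v}$.

The section $\psi_w$ is $S_k$-semi-invariant of weight $\mathrm{wt}_\eta(w)$. Lemma 3.2 therefore gives $\mathrm{wt}_\eta(v)=\mathrm{wt}_\eta(w)-\operatorname{ord}_v(\psi_w)\dot\beta$. Comparing with (4.1), we find
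$$\operatorname{ord}_v(\psi_w)=b_\eta(w,v).\tag{4.2}$$

The conormal bundle of $D_v$ in $U_{w,v}$ is trivial. Choose a uniformizer $z\in k(D_w)$ along $D_v$ whose class trivializes it. Then $\psi_wz^{-b_\eta(w,v)}$ restricts to a nowhere vanishing section on $C_v$, so
$$(\psi_wz^{-b_\eta(w,v)})|_{C_v}\in k^\times\psi_v.\tag{4.3}$$

For $\eta\ne0$ with support $J$, let $\Gamma_\eta$ be the space of $f\in H^0(A_J,L_\eta)$ such that
$$f|_{C_w}\in k(D_w)\,\psi_w\tag{4.4}$$
for all maximal $w\in\mathrm{Adm}$. By (4.3) and descending induction, (4.4) then holds for all $w\in\mathrm{Adm}$.

### 4.2. The path of a section

Fix $\eta\ne0$ with support $J$, and put $L=L_\eta$. For $v\in\rho_J(\mathrm{Adm})$, let $\bar C_v\subset\bar Y_v$ be the cell and the Schubert variety in $A_J$.

For a cover $u\lessdot v$ of minimal representatives, $\rho_J$ identifies $C_v\cup C_u$ with $\bar C_v\cup\bar C_u$. By (4.2) and normality, $\psi_v$ is a section of $L$ on $\bar Y_v$ that vanishes exactly on the boundary.

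Choose a total order $\prec$ on $\rho_J(\mathrm{Adm})$ refining the Bruhat order. We order formal sums $\sum m_v[v]$ by comparing their coefficients at the $\prec$-largest element where they differ.

Let $f\neq0$ be a section of $L^n$, $n\ge0$, on a union of Schubert varieties in $A_J$. We define a formal sum $\gamma(f)$ recursively. If $n=0$, put $\gamma(f)=0$. Otherwise let $v$ be the $\prec$-smallest element with $f|_{\bar Y_v}\ne0$, and put
$$m=\min\Big(n,\ \min_{u\lessdot v}\frac{\operatorname{ord}_u(f|_{\bar Y_v})}{b_\eta(v,u)}\Big).$$
Then $m>0$, since $f$ vanishes on the boundary of $\bar Y_v$. For sufficiently divisible $N$, the section $f'=f^N/\psi_v^{Nm}$ is regular on $\bar Y_v$. If $m<n$, it is non-zero on the boundary. Define
$$\gamma(f)=m[v]+\tfrac1N\gamma(f').$$

Induction shows that this is independent of $N$ and that $\gamma(f^N)=N\gamma(f)$. The result has the form $\sum_{j=1}^rm_j[v_j]$, with $v_1>\dots>v_r$, $m_j>0$ and $\sum m_j=n$.

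**Lemma 4.2.** *Let $n>0$ and $\gamma(f)=\sum_{j=1}^rm_j[v_j]$. Let $g\ne0$ be a section of $L^n$ on the same union, with $\gamma(g)\ge\gamma(f)$. Let $\mathfrak O$ be a valuation ring with primes $0=\mathfrak p_1\subset\dots\subset\mathfrak p_r$, the last one maximal. Suppose given a map $\operatorname{Spec}\mathfrak O\to\bar Y_{v_1}$ sending each $\mathfrak p_j$ into $\bar C_{v_j}$.*

*Then the pullback of $f$ is non-zero, and $g/f\in\mathfrak O$. The residue of $g/f$ lies in $k$, and it is non-zero if and only if $\gamma(g)=\gamma(f)$.*

*Proof.* We use induction on $r$. Let $f'=f^N/\psi_{v_1}^{Nm_1}$. If $r=1$, it is a non-zero constant. If $r>1$, it is non-zero modulo $\mathfrak p_2$ by induction. So $f$ has non-zero pullback.

If $g$ vanishes on $\bar Y_{v_1}$, the assertion is clear. Otherwise the inequality $\gamma(g)\ge\gamma(f)$ forces $\gamma(g)$ to begin with $m[v_1]$ for some $m\ge m_1$. Then $g'=g^N/\psi_{v_1}^{Nm_1}$ is regular on $\bar Y_{v_1}$, and $(g/f)^N=g'/f'$. If $r=1$, this is a non-zero constant and $\gamma(g)=\gamma(f)$.

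If $r>1$, then $\gamma(g')\ge\gamma(f')$, with equality exactly when $\gamma(g)=\gamma(f)$. The element $g'/f'$ lies in $\mathfrak O_{\mathfrak p_2}$. By induction, its image modulo $\mathfrak p_2$ lies in $\mathfrak O/\mathfrak p_2$ and has residue as asserted. Hence $g'/f'\in\mathfrak O$. The assertion passes to the $N$-th root $g/f$, since $k$ is algebraically closed. ∎

Any finite chain of specializations is realized by a valuation ring, so such an $\mathfrak O$ always exists.

Lemma 4.2 shows that sections with distinct paths are linearly independent. Suppose instead that $\gamma(g)=\gamma(f)$, and let $c$ be the residue of $g/f$. Then $g-cf$ is zero or has a larger path. Its path is not $\gamma(f)$, because $(g-cf)/f$ has residue zero. It is not smaller, because the lemma with denominator $g-cf$ would then give $1=0$. Consequently:

$(\ast)$ *If $\gamma(\cdot)$ takes finitely many values on a vector space of sections, then any choice of one section for each value is a basis.*

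**Lemma 4.3.** *If $0\ne f\in\Gamma_\eta$, then $\gamma(f)\in\mathrm{LS}_\eta$. In particular, $\dim\Gamma_\eta\le\dim V_{c(\eta)}$.*

*Proof.* Refine the directions of $\gamma(f)$ to a saturated chain $v_1=u_0\gtrdot\dots\gtrdot u_l=v_r$. Let $\sigma_h$ be the sum of the coefficients of $u_0,\dots,u_h$ in $\gamma(f)$, and put $\sigma_{-1}=0$. For sufficiently divisible $N$, the definition of $\gamma(f)$ gives non-zero sections
$$f_0=f^N|_{\bar Y_{u_0}},\qquad f_{h+1}=\big(f_h/\psi_{u_h}^{N(\sigma_h-\sigma_{h-1})}\big)\big|_{\bar Y_{u_{h+1}}}.$$

We claim that $f_h=g_h^N\psi_{u_h}^{N(1-\sigma_{h-1})}$ for some $g_h\in k(D_{u_h})$. For $h=0$ this is (4.4). Assume it for some $h<l$, and put $b=b_\eta(u_h,u_{h+1})$. Since $f_{h+1}\neq0$, formula (4.2) gives
$$(1-\sigma_h)\,b=-\operatorname{ord}_{u_{h+1}}(g_h)\in\mathbb Z.$$
By (4.3), the claim holds for $h+1$, with $g_{h+1}$ a constant multiple of the restriction of $g_hz^{(1-\sigma_h)b}$.

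We have shown along the way that $\sigma_hb\in\mathbb Z$ for every cover in the chain. Thus $\gamma(f)$ is an LS path. The bound follows from $(\ast)$ and Proposition 3.1(1). ∎

### 4.3. Comparison with the lattices

We now determine $\mathcal L_i$, first on $X$ and then along the sections $x_\lambda$. For related results on line bundles on local models, see [FHLR, CL].

**Proposition 4.4.** *We have $\mathcal L_i|_X\simeq\mathcal O(qa_i)$.*

*Proof.* By linearity, it suffices to show that $\mathcal L_\eta|_X\simeq\mathcal O(\kappa)$, where $\kappa=qc(\eta)$, for all $\eta$ of full support.

Write $X_{\bar F}=\prod X_\varphi$, omitting the factors that are points, and put $d_\varphi=\dim X_\varphi$. Each $X_\varphi$ has Picard group $\mathbb Z$. Its canonical bundle is $\mathcal O(-h)$, where $h$ is the dual Coxeter number of $H$. Thus $\mathcal L_\eta$ restricts to $\boxtimes\,\mathcal O(\kappa_\varphi)$ with $\kappa_\varphi>0$. By Riemann–Roch,
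$$h^0(X_\varphi,\mathcal O(t))=\delta_\varphi\,t^{d_\varphi}\Big(1+\frac{hd_\varphi}{2t}+O(t^{-2})\Big),\qquad\delta_\varphi>0.$$

Since $\mathrm M_k$ is reduced, Lemma 3.3 embeds $H^0(\mathrm M,\mathcal L_\eta^n)\otimes k$ in $\Gamma_{nq\eta}$. Lemma 4.3 gives
$$h^0(X,\mathcal L_\eta^n)\le h^0(X,\mathcal O(n\kappa)).\tag{4.5}$$

We claim that both sides have the same leading term. Let $Y_w'$ be the normalization in $k(D_w)$ of the reduced orbit closure of $w$ in $\mathrm M_k$. Let $\deg_w$ be the degree of the $\mathbb Q$-line bundle $L_\eta$ on it. At the generic point of each boundary divisor, $Y'_w$ agrees with the corresponding $U_{w,v}$. Hence (4.2) gives
$$\deg_w=\sum_{v\lessdot w}b_\eta(w,v)\deg_v.$$
This is Chevalley's recursion for the degrees of the complex Schubert varieties in the proof of Proposition 3.1. By that proof, $\sum_\lambda\deg_{t_\lambda}$ is the degree of $\mathcal O(c(\eta))$ on $X$. By Lemma 3.3, it is also the degree of $L_\eta$ on $\mathrm M_k$. Flatness of $\mathrm M$ proves the claim.

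Comparing the first two terms of (4.5), we obtain
$$\prod_\varphi(\kappa/\kappa_\varphi)^{d_\varphi}=1,\qquad\sum_\varphi d_\varphi\,\kappa/\kappa_\varphi\le\sum_\varphi d_\varphi.$$
The inequality of arithmetic and geometric means forces $\kappa_\varphi=\kappa$ for all $\varphi$. ∎

Fix such isomorphisms. Then $x_\lambda^*\mathcal L_i^{-1}$ is a lattice in the line $E\,\xi_\lambda^{\otimes qa_i}$.

**Proposition 4.5.** *After rescaling the isomorphisms, $x_\lambda^*\mathcal L_i^{-1}$ is generated by $\xi_{i,\lambda}^{\otimes q}$ for all $i$ and $\lambda$.*

*Proof.* Let $c_{i,\lambda}\xi_\lambda^{\otimes qa_i}$ be a generator. Let $\phi_\lambda$ be the affine function on $\bar{\mathfrak a}$ with
$$\phi_\lambda(y_i)=\frac{\omega(c_{i,\lambda})}{qa_i}+(\lambda,y_i-o).$$
We must show that $\phi_\lambda$ is independent of $\lambda$.

By (2.2) and the linearization, $\phi_{n\lambda}(y_i)=\phi_\lambda(y_i)$ for $n\in N_G(F)\cap P_i$. So the $\phi_\lambda$ extend to continuous functions on $\mathcal A$, affine on each alcove, with $\phi_{n\lambda}(ny)=\phi_\lambda(y)$ for all $n\in N_G(F)$.

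Let $\theta$ be a non-divisible relative root, and suppose $\lambda'=s_\theta\lambda\ne\lambda$. Then $\phi_\lambda-\phi_{\lambda'}$ vanishes on all walls parallel to $\ker\theta$. We will show that, on each alcove, its derivative along $\ker\theta$ is zero. It is then a function of $\theta$ alone, and it is affine between consecutive such walls. So it vanishes, which proves the proposition. By equivariance it suffices to treat the alcove $\mathfrak a$, for all $\lambda$ and $\theta$.

Let $\zeta=\sum\zeta_iy_i$, with $\sum\zeta_i=0$, be a rational vector in $\ker\theta$. Scale it so that $\zeta_i\in qa_i\mathbb Z$. The line bundle $\mathcal N=\bigotimes\mathcal L_i^{\zeta_i/(qa_i)}$ is trivialized on $X$, so $\mathcal N=\mathcal O(\Delta)$ for a vertical Cartier divisor $\Delta$ on $\mathrm M$. Since $(\lambda,\zeta)=(\lambda',\zeta)$, what we need is
$$x_\lambda^*\Delta=x_{\lambda'}^*\Delta.$$

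Choose the sign of $\theta$ so that $U_\theta$ fixes $x_\lambda$. Let $1\ne u\in U_{-\theta}(F)$. Then $u=u'nu''$, with $u',u''\in U_\theta(F)$ and $n$ representing $s_\theta$. Hence $ux_\lambda=u'x_{\lambda'}$. The map $t\mapsto\theta^\vee(t)ux_\lambda$ therefore extends to a map $\mathbb P^1_E\to X$ sending $\{0,\infty\}$ to $\{x_\lambda,x_{\lambda'}\}$.

Let $Z$ be the closure of its image in $\mathrm M$. The curve $Z_k$ is connected and $S_k$-stable. It is fixed pointwise by the subtorus $S_\theta=(\ker\theta)^\circ$. So $S_\theta$ acts on $\mathcal N|_{Z_k}$ by a single character.

By (4.1), the weight of $\mathcal N$ at $w$ is $-w\zeta$ plus a constant. We have $t_\lambda\in Z_k$ and $t_\lambda\zeta=\zeta$. Hence $w\zeta-\zeta$ is orthogonal to $\ker\theta$, and in particular to $\zeta$, at every $S_k$-fixed point $w\in Z_k$. As $w\zeta$ and $\zeta$ have the same length, $w\zeta=\zeta$.

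Each component of $Z_k$ is thus the closure of a one-dimensional orbit, with equal weights of $\mathcal N$ at its two ends. So $\mathcal N$ has degree zero on every component. Take a regular projective model of $\mathbb P^1_E$ mapping to $Z$. By Zariski's lemma, the pullback of $\Delta$ to it is a rational multiple of the special fiber. Restricting to the sections $0$ and $\infty$ gives $x_\lambda^*\Delta=x_{\lambda'}^*\Delta$. ∎

**Theorem 4.6.** *Let $\eta\ne0$ have support $J$.*

1. $H^0(\mathrm M_J,\mathcal L_\eta)=\mathsf R_{q\eta}$.
2. *There are isomorphisms $\bar{\mathsf R}_\eta\simeq\Gamma_\eta$, compatible with multiplication.*
3. *For each choice of $\prec$, the space $\bar{\mathsf R}_\eta$ has a basis $(f_\gamma)_{\gamma\in\mathrm{LS}_\eta}$ with $\gamma(f_\gamma)=\gamma$.*

*Proof.* (1) The map $\mathrm M\to\mathrm M_J$ is proper and birational with normal target, so we may compute on $\mathrm M$. By normality, a section on $X$ extends to $\mathrm M$ if and only if it has no pole along any $D_{t_\lambda}$.

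The element $\varpi$ is a uniformizer along $D_{t_\lambda}$, and the sections $gx_\lambda$, $g\in I$, pass through all its $k$-points. So the condition is integrality along all these sections. By Proposition 4.5, $g\xi_{q\eta,\lambda}$ generates $(gx_\lambda)^*\mathcal L_\eta^{-1}$. This proves (1).

(2) Send $f\in\mathsf R_\eta$ to the unique $q$-th root of the restriction of $f^q$ to the perfect scheme $A_J$. This map is linear and multiplicative. Its kernel is $\varpi\mathsf R_\eta$, as one sees by evaluating along the $gx_\lambda$.

To see that the image lies in $\Gamma_\eta$, let $f_\lambda\in V_{c(\eta)}^*$ be the weight vector with $f_\lambda(\xi_{\eta,\lambda})=1$. By the Iwahori decomposition, $f_\lambda(g\xi_{\eta,\lambda})$ is a unit for all $g\in I$. So $f_\lambda^q$ trivializes $\mathcal L_\eta$ on $D_{t_\lambda}$. The rational function $f/f_\lambda$ on $\mathrm M$ is regular at the generic point of $D_{t_\lambda}$, and its residue lies in $k(D_{t_\lambda})$. This is (4.4).

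The injection $\bar{\mathsf R}_\eta\to\Gamma_\eta$ is bijective by the bound in Lemma 4.3.

(3) This follows from $(\ast)$, Lemma 4.3 and Proposition 3.1(1). ∎

## 5. Flatness of Plücker local models

We now determine the relations of $\bar{\mathsf R}$ and deduce the main theorems.

### 5.1. Schubert ideals

For a non-empty lower set $\Theta\subset\mathrm{Adm}$, let $\mathfrak i_\Theta\subset\bar{\mathsf R}$ be the homogeneous ideal of sections vanishing on $\bigcup_{w\in\Theta}Y_w$. Write $\mathfrak i_w$ for the ideal of $Y_w$.

**Lemma 5.1.** *We have $\dim(\bar{\mathsf R}/\mathfrak i_\Theta)_\eta=\#\mathrm{LS}_\eta(\Theta)$ and $\mathfrak i_{\Theta\cap\Theta'}=\mathfrak i_\Theta+\mathfrak i_{\Theta'}$.*

*Proof.* Let $\eta\neq0$ have support $J$. Choose $\prec$ so that $\rho_J(\Theta)$ is an initial segment. A section $f\ne0$ then lies in $\mathfrak i_\Theta$ exactly when the first direction of $\gamma(f)$ is outside $\rho_J(\Theta)$. The first formula follows from $(\ast)$ and Theorem 4.6(3).

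The second formula follows by counting dimensions. Indeed, $\mathfrak i_{\Theta\cup\Theta'}=\mathfrak i_\Theta\cap\mathfrak i_{\Theta'}$, and $\rho_J$ preserves unions and intersections of lower sets. ∎

Fix $\eta\ne0$, an order $\prec$, and a basis $(f_\gamma)$ as in Theorem 4.6. The *leading term* of a non-zero tensor $\sum f_\gamma\otimes g_\gamma\in\bar{\mathsf R}_\eta\otimes\bar{\mathsf R}_{\eta'}$ is its non-zero term with the smallest $\gamma$. Let $\mathsf K(\eta,\eta')$ be the kernel of the multiplication map
$$\bar{\mathsf R}_\eta\otimes\bar{\mathsf R}_{\eta'}\to\bar{\mathsf R}_{\eta+\eta'}.$$

**Proposition 5.2.**

1. *Suppose a tensor has leading term $f_\gamma\otimes g_\gamma$, and its product vanishes on $Y_{w_1}$, with $w_1$ as in (3.1). Then $g_\gamma\in\mathfrak i_{w(\gamma)}$.*
2. *The multiplication map is surjective. For every non-zero $g\in(\mathfrak i_{w(\gamma)})_{\eta'}$, some element of $\mathsf K(\eta,\eta')$ has leading term $f_\gamma\otimes g$.*

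*Proof.* (1) Choose a valuation ring mapping to $Y_{w_1}$, with a chain of primes from zero to the maximal ideal that lies over the generic points of $Y_{w_1},\dots,Y_{w_r}$. Lemma 4.2 applies to the composite with $\rho_J$.

Pull back the equation $\sum_{\gamma'\ge\gamma}f_{\gamma'}g_{\gamma'}=0$, divide by $f_\gamma$, and pass to the residue field. The terms with $\gamma'>\gamma$ vanish. So $g_\gamma$ vanishes at the generic point of $Y_{w(\gamma)}$.

(2) Filtering the kernel by leading terms and using (1), we get
$$\dim\mathsf K(\eta,\eta')\le\sum_\gamma\dim(\mathfrak i_{w(\gamma)})_{\eta'}.$$
By Lemma 5.1 and Proposition 3.1(2), the right side equals
$$\dim\bar{\mathsf R}_\eta\cdot\dim\bar{\mathsf R}_{\eta'}-\dim\bar{\mathsf R}_{\eta+\eta'}.$$
This number is also a lower bound for the dimension of the kernel. So equality holds, and both assertions follow. ∎

**Proposition 5.3.** *For $w\in\mathrm{Adm}$ and $\eta\ne0$ with support $J$,*
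$$(\mathfrak i_w)_\eta=\sum_{i\in J}(\mathfrak i_w)_{\mathbf e_i}\,\bar{\mathsf R}_{\eta-\mathbf e_i}.$$

*Proof.* Put $\Theta_i=\{x\in\mathrm{Adm}\mid\rho_{\{i\}}(x)\le\rho_{\{i\}}(w)\}$. By Deodhar's criterion [BB, Theorem 2.6.1], an element $x\in\mathrm{Adm}$ lies in $\bigcap_{i\in J}\Theta_i$ if and only if $\rho_J(x)\le\rho_J(w)$. Lemma 5.1 therefore gives
$$(\mathfrak i_w)_\eta=\sum_{i\in J}(\mathfrak i_{\Theta_i})_\eta.$$

Let $0\neq f\in(\mathfrak i_{\Theta_i})_\eta$. Choose the basis $(f_\gamma)$ of $\bar{\mathsf R}_{\mathbf e_i}$ for an order in which $\rho_{\{i\}}(\Theta_i)$ is an initial segment. By Proposition 5.2(2), $f$ is the product of a tensor $\sum f_\gamma\otimes g_\gamma$. After subtracting elements of the kernel, we may assume that its leading term satisfies $g_\gamma\notin\mathfrak i_{w(\gamma)}$.

By Proposition 5.2(1), $f$ does not vanish on $Y_{w_1}$. Hence the first direction of $\gamma$ lies outside $\rho_{\{i\}}(\Theta_i)$. The same holds for all larger paths. So every $f_{\gamma'}$ occurring in the tensor lies in $(\mathfrak i_w)_{\mathbf e_i}$. ∎

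### 5.2. Proofs of the main theorems

Let $\mathsf R^J\subset\mathsf R$ be the sum of the $\mathsf R_\eta$ with $\eta$ supported in $J$.

**Theorem 5.4.** *The map $\operatorname{Sym}\big(\bigoplus_{j\in J}\mathcal V_j^*\big)\to\mathsf R^J$ is surjective. Its kernel is generated in the degrees $\mathbf e_i+\mathbf e_j$, for $i,j\in J$.*

*Proof.* Each $\mathsf R_\eta$ is finite free over $\mathcal O_E$. By Nakayama's lemma, it suffices to prove both assertions modulo $\varpi$. Surjectivity follows from Proposition 5.2(2).

By Propositions 5.2 and 5.3, every leading term of $\mathsf K(\mathbf e_i,\eta')$ is the leading term of an element of $\sum_j\mathsf K(\mathbf e_i,\mathbf e_j)\,\bar{\mathsf R}_{\eta'-\mathbf e_j}$. Here $j$ runs through the support of $\eta'$, and we multiply in the second factor. Subtracting leading terms successively gives
$$\mathsf K(\mathbf e_i,\eta')=\sum_j\mathsf K(\mathbf e_i,\mathbf e_j)\,\bar{\mathsf R}_{\eta'-\mathbf e_j}.\tag{5.1}$$

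Let $\mathsf Q$ be the quotient of the symmetric algebra over $k$ by the quadratic relations. We show that $\mathsf Q_\eta=\bar{\mathsf R}_\eta$, by induction on the total degree. Write $\eta=\mathbf e_i+\eta'$. By induction, $\mathsf Q_\eta$ is a quotient of $\bar{\mathsf R}_{\mathbf e_i}\otimes\bar{\mathsf R}_{\eta'}$. By (5.1), the subspace $\mathsf K(\mathbf e_i,\eta')$ maps to zero in $\mathsf Q_\eta$. Thus $\mathsf Q_\eta=\bar{\mathsf R}_\eta$. ∎

*Proof of Theorem 1.3.* The kernel of $\mathcal V_i^*\otimes\mathcal V_j^*\to\mathsf R_{\mathbf e_i+\mathbf e_j}$ is the annihilator of the direct summand $(\mathcal V_i\otimes\mathcal V_j)_+$. So PL2 says exactly that the quadratic relations of $\mathsf R^J$ vanish on $(\ell_j)$.

By Theorem 5.4, $\mathrm M_J^{\rm Pl}$ is the closed subscheme of $\prod_{j\in J}\mathbb P(\mathcal V_j)$ with multihomogeneous coordinate ring $\mathsf R^J$. This ring is torsion-free, so $\mathrm M_J^{\rm Pl}$ is flat.

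Put $\eta=\sum_{j\in J}\mathbf e_j$. The Segre embedding, Theorem 4.6(1) and the ampleness of $\mathcal L_\eta$ give
$$\mathrm M_J^{\rm Pl}=\operatorname{Proj}\bigoplus_n\mathsf R_{nq\eta}=\operatorname{Proj}\bigoplus_nH^0(\mathrm M_J,\mathcal L_\eta^n)=\mathrm M_J.$$

The lattices $\mathcal V_j$ are stable under $\mathcal G_J(\mathcal O)$. They are therefore representations of $\mathcal G_J$, since $\mathcal G_J$ is smooth and $k$ is algebraically closed. The isomorphism is the identity on $X$, so it is equivariant by flatness. ∎

*Proof of Theorem 1.4.* Each ideal $\mathfrak i_\Theta$ is radical. Its part in degrees supported in $J$ defines the corresponding reduced union of Schubert varieties in $\mathrm M_J\otimes k$.

The space $(\mathfrak i_w)_{\mathbf e_j}$ is the annihilator of $\mathcal V_{j,w}$. So the first assertion is Proposition 5.3. The second is the identity $\mathfrak i_{\Theta\cap\Theta'}=\mathfrak i_\Theta+\mathfrak i_{\Theta'}$ of Lemma 5.1. ∎
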